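\documentclass[a4paper,oneside,final]{article}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\begin{document}

\title{Stochastic Differential Equations with Lipschitz Coefficients Driven by Fractional and Standard Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a multidimensional stochastic differential equation driven by a standard Brownian motion and an independent fractional Brownian motion with Hurst parameter $H>1/2$ has a unique strong solution under It\^{o}'s conditions: the coefficients are measurable in time, and Lipschitz with linear growth in space. No differentiability or ellipticity is assumed. When the Brownian term is absent, uniqueness holds path by path. The proof bounds the Sobolev norms of the Euler flow by means of a forward--backward decomposition of the fractional noise. Examples show that the Lipschitz condition cannot be weakened to a H\"{o}lder condition and that independence cannot be dropped.
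\end{abstract}

\section{Introduction}

Let $B^H$ be an $m$-dimensional fractional Brownian motion (fBm), that is, a centered Gaussian process whose components are independent and have covariance
\[
R_H(s,t)=\tfrac12\left(t^{2H}+s^{2H}-|t-s|^{2H}\right).
\]
We always take $\frac12<H<1$. The process is then not a semimartingale, but its paths are H\"{o}lder continuous of any order below $H$. One can therefore integrate against it path by path, following Young \cite{Young} and Z\"{a}hle \cite{Zahle}.

We are concerned with the equation in $\R^d$
\begin{equation}\label{sde}
X_t=X_0+\int_0^t b(s,X_s)\dd s+\int_0^t\sigma_W(s,X_s)\dd W_s+\int_0^t\sigma_H(s,X_s)\dd B^H_s ,
\end{equation}
where $W$ is an $r$-dimensional Brownian motion independent of $B^H$. The integral against $W$ is an It\^{o} integral and the one against $B^H$ is pathwise. If $\sigma_H=0$, It\^{o}'s theorem gives a unique strong solution for coefficients that are measurable in $t$ and Lipschitz in $x$, with linear growth. We prove that the same hypotheses suffice for (\ref{sde}), for every $H\in(\frac12,1)$.

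When $\sigma_W=0$, the pathwise theory \cite{Lyons,NR} gives uniqueness if $\sigma_H$ has more than $1/H$ derivatives in the H\"{o}lder scale. Davie \cite{Davie} showed that for general H\"{o}lder drivers this exponent cannot be lowered. For fBm, Matsuda and Perkowski \cite{MP} and Matsuda and Mayorcas \cite{MM} went below it under an ellipticity assumption. The latter authors obtain pathwise uniqueness for elliptic $\sigma_H\in C^\kappa$ with $\kappa>1/(2H)$, and they raise the question of conditions for path-by-path uniqueness. Without ellipticity or special structure we know of no earlier result below $1/H$, so our theorem appears to be new already for $b=\sigma_W=0$.

The mixed equation was studied by Kubilius \cite{Kubilius} in dimension one. Guerra and Nualart \cite{GN}, whose theorem we improve, solved it in any dimension. They take $b$ and $\sigma_W$ continuous in time and Lipschitz in space. They require $\partial_x\sigma_H$ to be bounded and H\"{o}lder in $x$ of order $\delta>2(1-H)$, and both $\sigma_H$ and $\partial_x\sigma_H$ to be H\"{o}lder in $t$ of order $\beta>1-H$. Mishura and Shevchenko \cite{MS} allowed dependent noises, and da Silva, Erraoui and Essaky \cite{SEE} allowed Osgood-type moduli for $b$ and $\sigma_W$. Both papers take $\partial_x\sigma_H$ Lipschitz. Friz, Hocquet and L\^{e} \cite{FHL} treat rough drivers with smoother coefficients. Bugini, Coghi, L\^{e} and Ling \cite{BCLL} prove weak well-posedness for irregular coefficients when $\sigma_W$ is uniformly elliptic. These extensions go in other directions and are not contained in our theorem.

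The difficulty is that linearizing (\ref{sde}) produces $\int\partial_x\sigma_H(s,X_s)\dd B^H_s$, whose integrand is merely bounded. Adaptedness does not control such an integral. However, the Euler scheme is invertible. Its present position is thus a function of the starting point and the past noise, and also a function of the end point and the future noise. We split the integral into a forward and a backward part, each with Gaussian exponential moments. After integration over the starting point, a change of variables allows us to freeze the end point in the backward part. This gives $W^{1,p}$ bounds for the Euler flow, for all $p$, which depend on the coefficients only through their Lipschitz and growth constants.

The splitting is a fractional counterpart of the Lyons--Zheng decomposition \cite{LZ}. The change of variables is in the spirit of the density estimates of \cite{Cruzeiro,FLT}. We pass from an almost Lipschitz flow to uniqueness by telescoping, as Shaposhnikov \cite{Shap} did in his proof of Davie's theorem \cite{Davie2} for additive Brownian noise.

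Section 2 contains the assumptions and the main results, and Section 3 the estimates for integrals against $B^H$. The Euler flow is studied in Section 4. Uniqueness is proved in Section 5 and existence in Section 6. Section 7 gives the counterexamples.

\section{Preliminaries}

We work on $[0,T]$, on a complete probability space with a filtration $\{\mathcal G_t\}$ satisfying the usual conditions. The process $W$ is a $\mathcal G_t$-Brownian motion, $B=B^H$ is adapted and independent of $W$, and $X_0$ is any $\mathcal G_0$-measurable random vector. The coefficients $b,\sigma_W,\sigma_H$ are Borel functions on $[0,T]\times\R^d$ with values in $\R^d$, $\R^{d\times r}$ and $\R^{d\times m}$. Our only assumption on them is the following.

\begin{itemize}
\item[(L)] There is $L>0$ such that each $\phi\in\{b,\sigma_W,\sigma_H\}$ satisfies
\[
|\phi(t,x)-\phi(t,y)|\le L|x-y|,\qquad |\phi(t,0)|\le L,
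\]
for all $t\in[0,T]$ and $x,y\in\R^d$.
\end{itemize}

We write $D_R$ for the closed ball of radius $R$ centered at $0$, and $\la x\ra=(1+|x|^2)^{1/2}$. The $\eta$-H\"{o}lder seminorm of a path is $[f]_\eta$, and $\|f\|_\eta=\|f\|_\infty+[f]_\eta$.

Since $\sigma_H$ is only measurable in time, we must say what the last integral in (\ref{sde}) means. Let $G$ be the continuous version of the field of Wiener integrals
\[
G(t,x)=\int_0^t\sigma_H(s,x)\dd B_s,
\]
and put $G_{s,t}(x)=G(t,x)-G(s,x)$. For a path $f$ which is H\"{o}lder continuous of some order larger than $1-H$, we set
\begin{equation}\label{defint}
\int_0^t\sigma_H(s,f_s)\dd B_s=\lim_{|\pi|\to0}\sum_{[u,v]\in\pi}G_{u,v}(f_u),
\end{equation}
where $\pi$ runs over the partitions of $[0,t]$. This is the nonlinear Young integral of \cite{CG,HL}. We check in Section 3 that, outside one null set, the limit exists for all such $f$. We also check that it is the usual Riemann--Stieltjes integral if $\sigma_H$ is H\"{o}lder in time of order $\beta>1-H$, as in \cite{GN}.

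\begin{definition}
A solution of (\ref{sde}) is a $\mathcal G_t$-adapted process whose paths are almost surely H\"{o}lder continuous of some order larger than $1-H$ and satisfy (\ref{sde}). It is strong if it is adapted to the completed filtration generated by $X_0$, $B$ and $W$.
\end{definition}

\begin{theorem}\label{main}
Let $H\in(\frac12,1)$ and assume (L). Then Equation (\ref{sde}) has a solution $X$, which is unique up to indistinguishability and is strong. Moreover,
\begin{equation}\label{moments}
\E\left[\|X\|_\eta^p\,\one_{\{|X_0|\le M\}}\right]<\infty\qquad\text{for all }\eta<\tfrac12\text{ and }p,M\ge1 .
\end{equation}
\end{theorem}

\begin{theorem}\label{flow}
Assume (L), and let $X(x)$ be the solution starting at $x\in\R^d$.
\begin{enumerate}
\item[(i)] The field $X_t(x)$ has a jointly continuous version. For all $p>d$ and $M\ge1$,
\[
\E\Big[\sup_{t\le T}\|X_t(\cdot)\|^p_{W^{1,p}(D_M)}\Big]\le C(p,M,L,T,H,d,r,m).
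\]
\item[(ii)] Suppose $\sigma_W=0$. Then, outside a single null set and for every $x\in\R^d$, the path $X(x)$ is the one and only function, H\"{o}lder continuous of some order larger than $1-H$, that satisfies (\ref{sde}) with $X_0=x$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Remark} \ The hypotheses of \cite[Theorem 2.2]{GN} imply (L), and (\ref{moments}) implies the conditional integrability that is part of the notion of solution there. So Theorem \ref{main} contains that theorem. In \cite{GN} the fBm may be replaced by any process with H\"{o}lder paths of order greater than $\frac12$. By the examples in \cite{Davie}, this is not possible under (L).

\section{Integral estimates}

Fix $\eta\in(1-H,\frac12)$, and choose $\gamma\in(\frac12,H)$ and $\theta\in(0,1)$ such that
\[
\nu:=\gamma+\theta\eta>1 .
\]
Constants $C$ may depend on $L,T,H$, the dimensions, these exponents and the parameters of the statement at hand. They never depend on the discretization level $n$ introduced below.

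For $F:[0,T]\times\R^d\to\R^d$, let $[F]_R$ be the least constant such that
\[
|F_{s,t}(x)|\le[F]_R(t-s)^\gamma,\qquad |F_{s,t}(x)-F_{s,t}(y)|\le[F]_R(t-s)^\gamma|x-y|^\theta
\]
for $s<t$ and $x,y\in D_R$. We write $[F]$ when $R=\infty$. The first lemma is Young's classical estimate.

\begin{lemma}\label{young}
Let $[F]_R<\infty$ and let $f:[s,t]\to D_R$ be $\eta$-H\"{o}lder. For every partition $\pi$ of $[s,t]$,
\begin{equation}\label{youngest}
\Big|\sum_{[u,v]\in\pi}F_{u,v}(f_u)-F_{s,t}(f_s)\Big|\le C[F]_R[f]_\eta^\theta(t-s)^\nu .
\end{equation}
The sums converge as $|\pi|\to0$, and their limit satisfies the same bound.
\end{lemma}

\begin{proof}
If $\pi$ has $k+1\ge2$ intervals, some interior point $u$ has neighbours with $u^+-u^-\le2(t-s)/k$. Deleting $u$ changes the sum by $F_{u,u^+}(f_u)-F_{u,u^+}(f_{u^-})$, whose norm is at most $[F]_R[f]_\eta^\theta(2(t-s)/k)^\nu$. Repeating this and summing over $k$ gives (\ref{youngest}). Applied on each interval of $\pi$, (\ref{youngest}) shows that any refinement changes the sum by $O(|\pi|^{\nu-1})$.
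\end{proof}

\begin{lemma}\label{field}
Under (L), $G$ has a continuous version, and $\E[G]_R^p\le C$ for all finite $p,R\ge1$. If $\sigma_H$ vanishes for $|x|\ge R$, then $[G]=[G]_R$.
\end{lemma}

\begin{proof}
For a deterministic integrand,
\begin{equation}\label{wiener}
\E\Big|\int\phi\dd B\Big|^2=H(2H-1)\iint\phi(u)\cdot\phi(v)\,|u-v|^{2H-2}\dd u\dd v .
\end{equation}
This is at most $C\|\phi\|^2_{L^2(0,T)}$. It is also at most $\|\phi\|_\infty^2(t-s)^{2H}$ if $\phi$ is supported in $[s,t]$. Since $G$ is Gaussian, Kolmogorov's criterion in time gives, for every $p$,
\[
\big\|[G(\cdot,0)]_\gamma\big\|_{L^p}\le C,\qquad\big\|[G(\cdot,x)-G(\cdot,y)]_\gamma\big\|_{L^p}\le C|x-y| .
\]
Now apply the criterion to $x\mapsto G(\cdot,x)$, which takes values in the closure of the smooth paths in $C^\gamma$. The last assertion holds because $G$ then vanishes for $|x|\ge R$.
\end{proof}

Letting the exponents run through the rationals, we see that (\ref{defint}) is well defined and is H\"{o}lder continuous in $t$ of an order greater than $\frac12$. An It\^{o} integral with almost surely bounded integrand is H\"{o}lder of every order below $\frac12$. Hence every solution has paths in $C^\eta$, whatever $\eta<\frac12$ we have fixed.

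Suppose that $\sigma_H$ is $\beta$-H\"{o}lder in time, locally uniformly in $x$, and take $\gamma>1-\beta$. For rational $x$, the Wiener integral $G(t,x)$ is then a Young integral, so
\[
|G_{s,t}(x)-\sigma_H(s,x)(B_t-B_s)|\le C_R[B]_\gamma(t-s)^{\beta+\gamma},\qquad x\in D_R .
\]
By continuity this holds for all $x\in D_R$. Thus (\ref{defint}) is the Riemann--Stieltjes integral.

\medskip
We turn to the forward--backward decomposition. For $n\ge1$ put $N=2^n$, $h=T/N$, $t_k=kh$ and
\[
\xi_k=B_{t_{k+1}}-B_{t_k},\qquad\zeta_k=W_{t_{k+1}}-W_{t_k},\qquad0\le k<N .
\]
Each component of $\xi=(\xi_k)$ has covariance matrix $\Gamma_{jk}=h^{2H}\rho(|j-k|)$, where
\[
\rho(l)=\tfrac12\left(|l+1|^{2H}+|l-1|^{2H}-2|l|^{2H}\right).
\]
We let $\Gamma$ act componentwise on $(\R^m)^N$ and split it into triangular parts, $\Gamma=\Gamma^++\Gamma^-$:
\[
(\Gamma^+f)_j=\sum_{k\le j}\Gamma_{jk}f_k,\qquad(\Gamma^-f)_j=\sum_{k>j}\Gamma_{jk}f_k .
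\]
Since $\Gamma$ is symmetric,
\begin{equation}\label{split}
\sum_kf_k\cdot\xi_k=\la\Gamma^+f,\Gamma^{-1}\xi\ra+\la\Gamma^-f,\Gamma^{-1}\xi\ra .
\end{equation}
Write $|f|_\Gamma^2=\la f,\Gamma f\ra$ and $|u|_*^2=\la u,\Gamma^{-1}u\ra$. The next lemma reflects the positive angle between the past and the future of fractional noise, in the sense of Helson and Szeg\H{o} \cite{HS}.

\begin{lemma}\label{triang}
For all $f\in(\R^m)^N$ we have $|\Gamma^\pm f|_*^2\le C|f|_\Gamma^2\le Ch\sum_k|f_k|^2$.
\end{lemma}

\begin{proof}
We have $\rho(0)=1$, $\rho(1)=2^{2H-1}-1$ and
\[
\rho(l)=H(2H-1)\int_0^1\!\!\int_0^1(l+s-t)^{2H-2}\dd s\dd t,\qquad l\ge1 .
\]
So $\rho$ is positive and decreasing, and $\rho(l)\le C(1+l)^{2H-2}$. The row sums of $\Gamma$ are therefore at most $Ch^{2H}N^{2H-1}\le Ch$, which gives the second inequality.

For the first one we may take $m=1$ and, by homogeneity, $h=1$. Set $\hat a(\vartheta)=\sum_ka_ke^{ik\vartheta}$. The representation $\rho(l)=c_H\int_\R e^{il\vartheta}(1-\cos\vartheta)|\vartheta|^{-1-2H}\dd\vartheta$ gives
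\begin{equation}\label{spectral}
|a|_\Gamma^2\ge c\int_{-\pi}^\pi|\hat a(\vartheta)|^2|\vartheta|^{1-2H}\dd\vartheta ,\qquad c>0.
\end{equation}
Let $\psi(\vartheta)=\sum_{l=0}^{N-1}\rho(l)e^{il\vartheta}$, where $0<|\vartheta|\le\pi$. The terms with $l\le1/|\vartheta|$ contribute at most $C|\vartheta|^{1-2H}$. By Abel summation, the others contribute at most $C|\vartheta|^{2-2H}|\vartheta|^{-1}$. Hence $|\psi(\vartheta)|\le C|\vartheta|^{1-2H}$. By (\ref{spectral}) and the Cauchy--Schwarz inequality,
\[
|\la a,\Gamma^+f\ra|=\frac1{2\pi}\Big|\int_{-\pi}^\pi\overline{\hat a}\,\hat f\,\psi\dd\vartheta\Big|\le C|a|_\Gamma|f|_\Gamma .
\]
The norm $|\cdot|_*$ is dual to $|\cdot|_\Gamma$, so $|\Gamma^+f|_*\le C|f|_\Gamma$. The bound for $\Gamma^-$ follows because $|\Gamma f|_*=|f|_\Gamma$.
\end{proof}

\begin{lemma}\label{girsanov}
Let $u$ be a Borel map of $(\R^m)^N$ into itself with $|u|_*\le K$ everywhere. Suppose that every $u_j$ depends only on the coordinates $k<j$, or that every $u_j$ depends only on the coordinates $k>j$. Then
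\[
\E\exp\la u(\xi),\Gamma^{-1}\xi\ra\le e^{K^2/2}.
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be the density of $\xi$. Then
\[
\varphi(y)\exp\left(\la u(y),\Gamma^{-1}y\ra-\tfrac12|u(y)|_*^2\right)=\varphi(y-u(y)).
\]
The triangular map $y\mapsto y-u(y)$ preserves Lebesgue measure, by Fubini's theorem. So the right-hand side has integral one.
\end{proof}

\section{Estimates for the Euler flow}

Let $\varrho$ be a smooth probability density supported in $D_1$. For $\phi\in\{b,\sigma_W,\sigma_H\}$ and $t\in[t_k,t_{k+1})$, put $k_n(t)=t_k$ and
\[
\phi^n(t,x)=\frac1h\int_{t_k}^{t_{k+1}}\!\!\int_{\R^d}\phi(s,x-2^{-n}y)\varrho(y)\dd y\dd s ,
\]
with $k_n(T)=T$. These functions are smooth and $L$-Lipschitz in $x$, and $|\phi^n(t,x)|\le3L\la x\ra$. The Euler process $X^n$ is defined by
\begin{align}
X^n_t=X_0&+\int_0^tb^n(s,X^n_{k_n(s)})\dd s+\int_0^t\sigma_W^n(s,X^n_{k_n(s)})\dd W_s\nonumber\\
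&+\int_0^t\sigma_H^n(s,X^n_{k_n(s)})\dd B_s ,\label{euler}
\end{align}
where all the integrals are finite sums. Let $\ell_k=h+|\zeta_k|+|\xi_k|$. If $6L\ell_k\le1$, define
\[
\Phi_k(x)=x+b^n(t_k,x)h+\sigma^n_W(t_k,x)\zeta_k+\sigma_H^n(t_k,x)\xi_k ,
\]
and otherwise let $\Phi_k$ be the identity. In both cases $\|\nabla\Phi_k-I\|\le\frac16$ and $|\Phi_k(x)-x|\le\frac12\la x\ra$. In particular, $\Phi_k$ is a diffeomorphism of $\R^d$ with positive Jacobian, determined by $(\zeta_k,\xi_k)$.

Write $\Phi_{i,j}=\Phi_{j-1}\circ\dots\circ\Phi_i$, with $\Phi_{i,i}$ the identity. On the event
\[
\Omega_n=\{6L\ell_k\le1\text{ for all }k<N\}
\]
we have $X^n_{t_j}=\Phi_{0,j}(X_0)$. Moreover, $P(\Omega_n^c)\le CN\,\E\ell_0^4\le C2^{-n}$.

To follow derivatives, we lift these maps to $z=(x,v)\in\R^{2d}$:
\[
\Psi_k(z)=(\Phi_k(x),\nabla\Phi_k(x)v),\qquad\Psi_{i,j}=\Psi_{j-1}\circ\dots\circ\Psi_i .
\]
Each $\Psi_k$ is a diffeomorphism with Jacobian $(\det\nabla\Phi_k(x))^2$. Let $\mu$ be the probability measure on $\R^{2d}$ with density proportional to $\la x\ra^{-d-1}\la v\ra^{-d-1}$. Define
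\begin{gather*}
A^1_k(z)=\log\frac{\la\Phi_k(x)\ra}{\la x\ra},\qquad A^2_k(z)=\log\frac{\la\nabla\Phi_k(x)v\ra}{\la v\ra},\\
J_k(z)=2\log\det\nabla\Phi_k(x)-(d+1)\left(A^1_k(z)+A^2_k(z)\right).
\end{gather*}
For $A\in\{A^1,A^2,J\}$ put $S^A_j(z)=\sum_{k<j}A_k(\Psi_{0,k}z)$. The change of variables formula reads, for every realization of the noise and every Borel $F\ge0$,
\begin{equation}\label{change}
\int F(\Psi_{0,j}z)\,e^{S^J_j(z)}\mu(\mathrm dz)=\int F\dd\mu .
\end{equation}

\begin{lemma}\label{taylor}
Let $A\in\{A^1,A^2,J\}$ and $e_k=h+|\zeta_k|^2+|\xi_k|^2$. There are deterministic Borel functions $\alpha_k:\R^{2d}\to\R^r$ and $f_k:\R^{2d}\to\R^m$, bounded by $C$, such that
\[
|A_k(z)-\alpha_k(z)\cdot\zeta_k-f_k(z)\cdot\xi_k|\le Ce_k .
\]
\end{lemma}

\begin{proof}
Suppose $6L\ell_k\le1$. The Hessian of $\log\la x\ra$ is $O(\la x\ra^{-2})$. By Taylor's formula, $A_k^1$, $A_k^2$ and $\log\det\nabla\Phi_k$ are equal, up to an error $C\ell_k^2$, to
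\[
\frac{x\cdot(\Phi_k(x)-x)}{\la x\ra^2},\qquad\frac{v\cdot(\nabla\Phi_k(x)-I)v}{\la v\ra^2},\qquad\operatorname{tr}(\nabla\Phi_k(x)-I).
\]
These are linear forms in $(h,\zeta_k,\xi_k)$ with bounded deterministic coefficients. If $6L\ell_k>1$, then $A_k=0$ and the same linear forms are at most $C\ell_k\le C\ell_k^2$. Finally, $\ell_k^2\le Ce_k$.
\end{proof}

The following proposition is the central estimate of the paper. Its proof is the only place where the independence of $B$ and $W$ is used.

\begin{proposition}\label{key}
For every $q>0$ there are $C$ and $n_0$ such that, for $n\ge n_0$ and $A\in\{A^1,A^2,J\}$,
\[
\E\int\exp\Big(q\max_{j\le N}|S^A_j|\Big)\dd\mu\le C .
\]
\end{proposition}

\begin{proof}
We first estimate one increment of $S^A$, and then the maximum.

\textit{Step 1.} Let $i<j$ and $\bar q=\pm q(t_j-t_i)^{-1/2}$. We claim that
\begin{equation}\label{increment}
\E\int\exp\left(\bar q\,(S_j^A-S_i^A)\right)\dd\mu\le C
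\end{equation}
for $n\ge n_0$, where $C$ and $n_0$ depend on $q$ but not on $i,j$.

Put $\tilde A_k=\bar q\,\one_{\{i\le k<j\}}A_k-\frac12J_k$. By Lemma \ref{taylor}, there are deterministic functions $\tilde\alpha_k,\tilde f_k$, bounded by $w_k:=C(1+|\bar q|\one_{\{i\le k<j\}})$, such that
\[
\tilde A_k(z)\le\tilde\alpha_k(z)\cdot\zeta_k+\tilde f_k(z)\cdot\xi_k+w_ke_k .
\]
The weights satisfy
\begin{equation}\label{weights}
h\sum_kw_k^2\le C,\qquad h\sum_kw_k\le C,\qquad hw_k\le Ch^{1/2}.
\end{equation}
Write $z_k=\Psi_{0,k}z$ and $F=(\tilde f_k(z_k))_{k<N}$. By (\ref{split}),
\[
\bar q\,(S_j^A-S_i^A)=\sum_{k<N}\tilde A_k(z_k)+\tfrac12S^J_N\le U_1+U_2+U_3+V+\tfrac12S_N^J,
\]
where
\begin{align*}
U_1&=\sum_k\tilde\alpha_k(z_k)\cdot\zeta_k,&U_2&=\sum_kw_ke_k,\\
U_3&=\la\Gamma^+F,\Gamma^{-1}\xi\ra,&V&=\la\Gamma^-F,\Gamma^{-1}\xi\ra .
\end{align*}
By H\"{o}lder's inequality, the left-hand side of (\ref{increment}) is at most
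\begin{equation}\label{holder}
\prod_{l=1}^3\Big(\E\int e^{6U_l}\dd\mu\Big)^{1/6}\cdot\Big(\E\int e^{2V}e^{S^J_N}\dd\mu\Big)^{1/2}.
\end{equation}
Lemma \ref{triang} and (\ref{weights}) show that $|\Gamma^\pm F|_*\le C$, for every $z$ and every realization of the noise.

Fix $z$. Given $B$, the point $z_k$ is a function of $\zeta_0,\dots,\zeta_{k-1}$. Hence
\[
\E e^{6U_1}\le\exp\Big(18h\sum_kw_k^2\Big)\le C .
\]
Next, apply Jensen's inequality with weights proportional to $w_k$ to the terms $|\xi_k|^2$, which all have the same law. This gives
\[
\E e^{6U_2}\le e^{6h\sum_kw_k}\prod_k(1-12hw_k)^{-r/2}\Big(1-12h^{2H}\sum_kw_k\Big)^{-m/2}\le C
\]
for large $n$, by (\ref{weights}) and because $2H>1$. Given $W$, the coordinate $(\Gamma^+F)_l$ depends only on $z_0,\dots,z_l$, hence only on $\xi_0,\dots,\xi_{l-1}$. Lemma \ref{girsanov} gives $\E e^{6U_3}\le C$.

For the last factor of (\ref{holder}) we use the end point $y=z_N$ as the variable. Put
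\[
\bar F_k(y)=\tilde f_k(\Psi_{k,N}^{-1}y),\qquad\bar V(y)=\la\Gamma^-\bar F(y),\Gamma^{-1}\xi\ra .
\]
Then $V(z)=\bar V(\Psi_{0,N}z)$, and (\ref{change}) gives
\[
\int e^{2V}e^{S_N^J}\dd\mu=\int e^{2\bar V(y)}\mu(\mathrm dy).
\]
For fixed $y$ and given $W$, the vector $\bar F_k(y)$ depends only on $\xi_k,\dots,\xi_{N-1}$. Therefore $(\Gamma^-\bar F(y))_l$ depends only on $\xi_{l+1},\dots,\xi_{N-1}$. As before, $|\Gamma^-\bar F(y)|_*\le C$, so Lemma \ref{girsanov} gives $\E e^{2\bar V(y)}\le C$. This proves (\ref{increment}).

\textit{Step 2.} For $0\le l\le n$, let $M_l$ be the largest absolute increment of $S^A$ over the $2^l$ dyadic intervals of length $T2^{-l}$. Then $\max_j|S_j^A|\le\sum_{l\le n}M_l$. Let $a_l=c2^{-l/2}$, with $c$ chosen so that $\sum_{l\ge0}a_l=1$. Step 1, with $qT^{1/2}/c$ in place of $q$, gives $\E\int e^{qM_l/a_l}\dd\mu\le C2^l$. By H\"{o}lder's inequality,
\[
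\E\int\exp\Big(q\sum_{l\le n}M_l\Big)\dd\mu\le\prod_{l\le n}(C2^l)^{a_l},
\]
and the product is bounded uniformly in $n$.
\end{proof}

\begin{proposition}\label{sobolev}
Let $p>d$, $M\ge1$ and $\Theta_n=\max_{i\le j}\|\Phi_{i,j}\|_{W^{1,p}(D_M)}$. There are $C$ and $n_0$ such that $\E\Theta_n^p\le C$ for $n\ge n_0$.
\end{proposition}

\begin{proof}
For $A\in\{A^1,A^2\}$ put $S^A_{i,j}(z)=\sum_{i\le k<j}A_k(\Psi_{i,k}z)$. These sums telescope:
\[
e^{S^{A^1}_{i,j}(z)}=\frac{\la\Phi_{i,j}(x)\ra}{\la x\ra},\qquad e^{S^{A^2}_{i,j}(z)}=\frac{\la\nabla\Phi_{i,j}(x)v\ra}{\la v\ra}.
\]
Every $d\times d$ matrix $Q$ satisfies $\|Q\|^p\le C\int|Qv|^p\la v\ra^{-p-d-1}\dd v$, by equivalence of norms. Since $S^A_{i,j}\circ\Psi_{0,i}=S^A_j-S^A_i$, formula (\ref{change}) gives
\[
\|\Phi_{i,j}\|^p_{W^{1,p}(D_M)}\le C\sum_A\int e^{pS^A_{i,j}}\dd\mu=C\sum_A\int e^{p(S_j^A-S_i^A)+S^J_i}\dd\mu .
\]
The last exponent is at most $2p\max_k|S^A_k|+\max_k|S^J_k|$, which does not depend on $i,j$. We conclude by Proposition \ref{key} and the Cauchy--Schwarz inequality.
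\end{proof}

We record two consequences of Morrey's inequality. First, for $p>d$ and $n\ge n_0$,
\begin{equation}\label{supbound}
\E\Big[\max_j\sup_{x\in D_M}|\Phi_{0,j}(x)|^p\Big]\le C .
\end{equation}
Second, suppose that the coefficients vanish for $|x|\ge R$. Then $\Phi_{i,j}-\mathrm{id}$ is supported in $D_{R+1}$. Fix $p>d$, $p\ge2$, so large that $\lambda=1-d/p$ satisfies $\lambda\nu>1$. For $n\ge n_0$ there is a random variable $\Lambda_n$ with $\E\Lambda_n^2\le C$ such that
\begin{equation}\label{almostlip}
|\Phi_{i,j}(x)-\Phi_{i,j}(y)|\le\Lambda_n\left(|x-y|^\lambda+|x-y|\right)
\end{equation}
for all $i\le j$ and $x,y\in\R^d$.

\section{Pathwise uniqueness}

Until Theorem \ref{unique} we assume that the coefficients vanish for $|x|\ge R$, and constants may depend on $R$. Put $G^n(t,x)=\int_0^t\sigma_H^n(s,x)\dd B_s$. By Lemma \ref{field}, all moments of $[G^n]$ are bounded uniformly in $n$. To treat solutions and Euler processes together, we also allow $n=\infty$, with $\phi^\infty=\phi$, $G^\infty=G$ and $k_\infty(s)=s$. For $n=\infty$ every time counts as a grid point.

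Let $a$ be a grid point and $\tau$ a stopping time with values in $[a,T]$. An \emph{$n$-solution on $[a,\tau]$} is an adapted process $Y$ on $[a,T]$, with paths in $C^\eta$, such that $Y_t=Y_a+\mathcal M_t+I_t$ for $a\le t\le\tau$, where
\begin{align*}
\mathcal M_t&=\int_a^tb^n(s,Y_{k_n(s)})\dd s+\int_a^t\sigma_W^n(s,Y_{k_n(s)})\dd W_s,\\
I_t&=\int_a^t\sigma_H^n(s,Y_{k_n(s)})\dd B_s .
\end{align*}
H\"{o}lder seminorms of $Y$ are taken on $[a,\tau]$. If $n<\infty$ and $s$ is a grid point, then $I_t-I_s$ is one of the Riemann sums in Lemma \ref{young}, with $F=G^n$. So for every $n\le\infty$, every grid point $s$ and $a\le s\le t\le\tau$,
\begin{equation}\label{local}
|I_t-I_s-G^n_{s,t}(Y_s)|\le C[G^n][Y]_\eta^\theta(t-s)^\nu .
\end{equation}

\begin{lemma}\label{apriori}
Every $n$-solution satisfies
\begin{equation}\label{pathbound}
[Y]_\eta\le C\left(1+[\mathcal M]_\eta+[G^n]^{1/(1-\theta)}\right).
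\end{equation}
In particular, $\E[Y]_\eta^p\le C$ for every $p\ge1$.
\end{lemma}

\begin{proof}
If $n<\infty$ and $s,t$ lie in one cell of the grid, then $|I_t-I_s|\le[G^n]|t-s|^\gamma$. Otherwise we split $[s,t]$ at its first grid point and use (\ref{local}). This gives
\[
[Y]_\eta\le[\mathcal M]_\eta+C[G^n]\left(1+[Y]_\eta^\theta\right).
\]
As $[Y]_\eta<\infty$ and $\theta<1$, (\ref{pathbound}) follows. The integrands in $\mathcal M$ are bounded, so the Burkholder and Kolmogorov inequalities bound the moments of $[\mathcal M]_\eta$.
\end{proof}

Let $d_n=\sup_{t,x}|G^n(t,x)-G(t,x)|$ and
\[
\varepsilon_n=2^{-n\eta}+\|d_n\|_{L^2}+\Big(\int_0^T\sup_x\left(|b^n-b|^2+|\sigma_W^n-\sigma_W|^2\right)(s,x)\dd s\Big)^{1/2},
\]
so that $d_\infty=\varepsilon_\infty=0$.

\begin{lemma}\label{eps}
We have $\varepsilon_n\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Dyadic averages converge in $L^2(0,T)$, and mollification changes a coefficient by at most $L2^{-n}$. Hence $\phi^n(\cdot,x)\to\phi(\cdot,x)$ in $L^2(0,T)$ for each $x$. By (\ref{wiener}), $G^n(t,x)\to G(t,x)$ in $L^2(\Omega)$ for each $(t,x)$. All these functions vanish for $|x|\ge R+1$. The Lipschitz bound on $\phi^n$ and the moment bound on $[G^n]$ allow us to replace the suprema by maxima over a fixed finite net, with an error that is small uniformly in $n$.
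\end{proof}

\begin{proposition}\label{compare}
Let $n'\le\infty$ and let $Y$ be an $n'$-solution on $[0,\tau]$. Let $n_0\le n<\infty$ and let $X^n$ be the Euler process starting at $Y_0$. For an integer $0\le l\le\min(n,n')$ put $\delta=T2^{-l}$ and $\kappa=\delta^\nu+\varepsilon_n+\varepsilon_{n'}$. Then
\begin{equation}\label{compareest}
\E\Big[\one_{\Omega_n}\sup_{t\le\tau}|Y_t-X^n_t|\Big]\le C\left(\delta^\eta+\delta^{-1}(\kappa^\lambda+\kappa)\right).
\end{equation}
\end{proposition}

\begin{proof}
We estimate the error made on one interval of length $\delta$, and then propagate it with the Euler flow.

\textit{Step 1.} Let $a=i\delta<T$, and let $Z=Z^i$ be the Euler process of level $n$ started at time $a$ from $Y_a$. For $t\in[a,a+\delta]$ put $\Delta_t=(Y_t-Z_t)\one_{\{t\le\tau\}}$. By Lemma \ref{apriori}, $\Delta$ is bounded in $L^2$.

On $\{t\le\tau\}$, (\ref{local}) shows that the integrals against $B$ over $[a,t]$ in the equations of $Y$ and $Z$ differ by at most
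\[
C\left([G^{n'}][Y]_\eta^\theta+[G^n][Z]_\eta^\theta\right)\delta^\nu+2(d_n+d_{n'}).
\]
The $L^2$ norm of this quantity is at most $C\kappa$. For $\phi\in\{b,\sigma_W\}$ and $a\le s\le\tau\wedge(a+\delta)$,
\begin{align*}
|\phi^{n'}(s,Y_{k_{n'}(s)})-\phi^n(s,Z_{k_n(s)})|\le{}&\sup_x|\phi^{n'}-\phi^n|(s,x)+L|\Delta_s|\\
&+C\left([Y]_\eta2^{-n'\eta}+[Z]_\eta2^{-n\eta}\right).
\end{align*}
The It\^{o} isometry, applied to the integral stopped at $\tau$, now gives
\[
\E|\Delta_t|^2\le C\kappa^2+C\int_a^t\E|\Delta_s|^2\dd s .
\]
By Gronwall's lemma, $\Delta^i:=\Delta_{a+\delta}$ satisfies $\|\Delta^i\|_{L^2}\le C\kappa$.

\textit{Step 2.} Let $\Phi^{i,j}$ be the composition of the maps $\Phi_k$ between the times $i\delta$ and $j\delta$. On $\Omega_n$ we have $Z^i_{(i+1)\delta}=\Phi^{i,i+1}(Y_{i\delta})$ and $X^n_{j\delta}=\Phi^{0,j}(Y_0)$. Therefore
\[
Y_{j\delta}-X^n_{j\delta}=\sum_{i<j}\left(\Phi^{i+1,j}(Y_{(i+1)\delta})-\Phi^{i+1,j}(Z^i_{(i+1)\delta})\right).
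\]
By (\ref{almostlip}), on $\Omega_n$,
\[
\sup_{t\le\tau}|Y_t-X_t^n|\le([Y]_\eta+[X^n]_\eta)\delta^\eta+\Lambda_n\sum_{i<2^l}\left(|\Delta^i|^\lambda+|\Delta^i|\right).
\]
Take expectations, and use Step 1 and the Cauchy--Schwarz inequality.
\end{proof}

As $n,n'\to\infty$, or as $n\to\infty$ with $n'=\infty$, the right-hand side of (\ref{compareest}) tends to $C(\delta^\eta+\delta^{\lambda\nu-1}+\delta^{\nu-1})$. This is arbitrarily small, because $\lambda\nu>1$. Also $P(\Omega_n)\to1$. We have thus proved two facts.
\begin{enumerate}
\item[(a)] The Euler processes form a Cauchy sequence in probability for the uniform norm.
\item[(b)] If $Y$ is an $\infty$-solution on $[0,\tau]$ and $X_0=Y_0$, then $\sup_{t\le\tau}|Y_t-X^n_t|\to0$ in probability.
\end{enumerate}

We return to general coefficients. Fix a smooth function $\chi$ equal to $1$ on $D_1$ and to $0$ outside $D_2$, and put $\chi_R(x)=\chi(x/R)$. The \emph{truncated coefficients} $\chi_R\phi$ have bounded support and satisfy (L). The field associated with them is $\chi_RG$.

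\begin{theorem}\label{unique}
\textbf{(Pathwise uniqueness)} Under (L), two solutions of (\ref{sde}) with the same initial value are indistinguishable.
\end{theorem}

\begin{proof}
Let $X,Y$ be two such solutions, and let $\tau_R=\inf\{t:|X_t|\vee|Y_t|\ge R\}\wedge T$. Both are $\infty$-solutions on $[0,\tau_R]$ for the truncated coefficients. By (b), they are limits of the same Euler processes on $[0,\tau_R]$, so they agree there. Almost surely, $\tau_R=T$ for large $R$.
\end{proof}

\section{Existence of solutions}

\begin{proposition}\label{compact}
If the coefficients satisfy (L) and have bounded support, then $X^n$ converges uniformly in probability to a strong solution of (\ref{sde}).
\end{proposition}

\begin{proof}
By (a), $X^n$ has a limit $X$. It is adapted to the completed filtration of $X_0,B,W$, because each $X^n$ is. Write $X^n=X_0+\mathcal M^n+I^n$ as in Section 5. By Lemma \ref{eps}, $\mathcal M^n$ converges uniformly in probability to
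\[
\mathcal M=\int_0^\cdot b(s,X_s)\dd s+\int_0^\cdot\sigma_W(s,X_s)\dd W_s .
\]
Put $I=X-X_0-\mathcal M$. Pass to a subsequence along which $X^n$, $\mathcal M^n$ and $G^n$ converge uniformly almost surely. By Fatou's lemma, $\liminf([X^n]_\eta+[G^n])<\infty$ almost surely. Hence $X\in C^\eta$, and (\ref{local}) gives in the limit
\[
|I_t-I_s-G_{s,t}(X_s)|\le K(t-s)^\nu
\]
with a finite random $K$. This holds first for dyadic $s$ and then, by continuity, for all $s<t$. Since $\nu>1$, the process $I$ is the limit (\ref{defint}) with $f=X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Uniqueness is Theorem \ref{unique}. For existence, let $X^{n,R}$ be the Euler processes for the truncated coefficients, and let $X^R$ be their limit. The processes $X^n$ and $X^{n,R}$ coincide on the event $\{\max_k|X^n_{t_k}|\le R-1\}$. By (\ref{supbound}), for $p>d$, $R\ge2$ and large $n$,
\[
P\Big(\max_k|X^n_{t_k}|>R-1,\ |X_0|\le M\Big)\le C2^{-n}+CR^{-p},
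\]
where $C$ does not depend on $R$. It follows that $X^n$ converges uniformly in probability to a process $X$, that $X=X^R$ almost surely on $\{\|X\|_\infty<R-1\}$, and that
\begin{equation}\label{tail}
P(\|X\|_\infty\ge R,\ |X_0|\le M)\le CR^{-p}.
\end{equation}
By the local character of the three integrals, $X$ is a solution. It is strong, being the limit of the $X^n$.

To prove (\ref{moments}), let $R\ge1$. Until it leaves the open unit ball, $X/R$ is an $\infty$-solution for the coefficients $\chi(x)\phi(t,Rx)/R$. These are supported in $D_2$ and satisfy (L) with a constant independent of $R$. Lemma \ref{apriori} gives
\[
\E\left[[X]_\eta^{2p}\one_{\{\|X\|_\infty<R\}}\right]\le CR^{2p}.
\]
Split $\Omega$ according to the dyadic size of $\|X\|_\infty$. On each piece use this bound, the Cauchy--Schwarz inequality, and (\ref{tail}) with an exponent larger than $2p$. Summing, we obtain (\ref{moments}), since $\eta\in(1-H,\frac12)$ was arbitrary.
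\end{proof}

\begin{proof}[Proof of Theorem \ref{flow}]
(i) Choose a subsequence along which, almost surely, $X^n(x)\to X(x)$ uniformly in time for every rational $x$. Almost surely $\Omega_n$ occurs for all large $n$. By Proposition \ref{sobolev} and Fatou's lemma, the lower limit $\Theta$ of $\Theta_n$ along this subsequence satisfies $\E\Theta^p\le C$. Morrey's inequality gives
\[
\sup_t|X_t(x)-X_t(y)|\le C\Theta|x-y|^{1-d/p}
\]
for rational $x,y\in D_M$. So the field extends continuously to all $x$. Repeating the argument with one given point added to the rationals shows that the extension is a version.

For each $t$, take a further subsequence along which $\Theta_n\to\Theta$. The maps $X^n_{k_n(t)}(\cdot)$ are then bounded in $W^{1,p}(D_M)$ and converge to $X_t(\cdot)$ at rational points. Hence $\|X_t(\cdot)\|_{W^{1,p}(D_M)}\le\Theta$.

(ii) Almost surely, $X(y)$ solves the equation for every rational $y$. Fix such an $\omega$ and a point $x$, and let $y\to x$ through the rationals. The paths $X(y)$ stay in a fixed ball, so they solve one truncated equation. As $\sigma_W=0$, they are bounded in $C^\eta$ by (\ref{pathbound}). Passing to the limit in (\ref{local}) shows that $X(x)$ is a solution.

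For uniqueness, fix an integer $R$ and consider the truncated coefficients. Take a subsequence along which $d_n\to0$ almost surely. By the lemmas of Fatou and Borel--Cantelli, almost every $\omega$ admits a further subsequence along which $\omega\in\Omega_n$ and $\Lambda_n+[G^n]$ is bounded. This subsequence does not depend on any initial point or solution.

Fix such an $\omega$, and let $Y$ be any function as in the statement which solves (\ref{sde}). By Lemma \ref{young}, $Y\in C^\eta$. It solves the truncated equation up to the time $\tau=\inf\{t:|Y_t|\ge R\}\wedge T$. Since $\sigma_W=0$, the seminorm $[\mathcal M]_\eta$ in (\ref{pathbound}) is bounded by a constant, and the proof of Proposition \ref{compare} needs no expectations. Along the subsequence it gives
\[
\sup_{t\le\tau}|Y_t-X^n_t|\le C(\omega)\left(\delta^\eta+\delta^{-1}(\kappa^\lambda+\kappa)\right),\qquad\kappa=\delta^\nu+\varepsilon_n+d_n(\omega),
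\]
where $X^n$ is the truncated Euler path starting at $Y_0$. Thus $Y$ is the limit of these paths on $[0,\tau]$. Two solutions with the same initial point therefore agree until one of them reaches the sphere of radius $R$. As $R$ is an arbitrary integer, they agree on $[0,T]$.
\end{proof}

\section{Sharpness of the assumptions}

The usual example shows that no H\"{o}lder exponent below one suffices. Let $d=m=1$, $b=\sigma_W=0$, $X_0=0$ and $\sigma_H(x)=|x|^\kappa$ with $\frac12\le\kappa<1$. By the chain rule for Young integrals, both $0$ and $\operatorname{sgn}(B_t)((1-\kappa)|B_t|)^{1/(1-\kappa)}$ are solutions.

For smoother coefficients the independence of $B$ and $W$ is not needed \cite{MS}. Under (L) it cannot be omitted.

\begin{proposition}
For every $H\in(\frac12,1)$ there are a filtration $\{\mathcal G_t\}$, a $\mathcal G_t$-Brownian motion $W$, an adapted fBm $B$ and coefficients satisfying (L), such that (\ref{sde}) with $X_0=0$ has two different solutions.
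\end{proposition}

\begin{proof}
Take $r=1$ and $d=m=2$. We regard $B$ as complex valued and write $u\cdot v=\operatorname{Re}(\bar uv)$. Fix $1<a<1/H$, and let $h_j=c_0j^{-a}$, $j\ge1$, with $\sum_j2h_j=T$. Put $s_j=\sum_{k\ge j}2h_k$. Split $[s_{j+1},s_j)$ into its left half $I_j'$ and its right half $I_j$. With $\beta_j(y)=\min(|y|,\sqrt{h_j})$, consider the system
\[
\mathrm dX_t=\sum_j\one_{I_j'}(t)\dd W_t,\qquad\mathrm dY_t=\sum_j\one_{I_j}(t)\,\beta_j(Y_t)\,e^{iX_t/\sqrt{h_j}}\cdot\mathrm dB_t ,
\]
with $X_0=Y_0=0$. Its coefficients satisfy (L). The component $X$ is determined by $W$, and $Y=0$ is a solution.

Let $\sqrt{h_j}Z_j$ be the increment of $W$ over $I_j'$, and let $\vartheta_j=X_{s_{j+1}}/\sqrt{h_j}$. On $I_j$ the exponential in the equation equals $u_j=e^{i(\vartheta_j+Z_j)}$. We shall construct $B$ so that its increment over $I_j$ is biased towards $u_j$.

\textit{Step 1.} Let $\psi_j(t)=h_j^{H-1}|I_j\cap[0,t]|$. We claim that
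\[
\tilde R(s,t)=R_H(s,t)-c^2\sum_j\psi_j(s)\psi_j(t)
\]
is a covariance for small $c>0$. Indeed, the squared norm of $g$ in the homogeneous Sobolev space $\dot H^{H-1/2}(\R)$ is a multiple of $\iint|g(s)-g(t)|^2|s-t|^{-2H}\dd s\dd t$. By scaling, all the derivatives $\psi_j'$ have the same finite norm. They are carried by disjoint intervals, so at most two of them contribute for a given pair $(s,t)$. Hence
\[
\Big\|\sum_ja_j\psi_j'\Big\|^2_{\dot H^{H-1/2}}\le C\sum_ja_j^2 .
\]
By duality, $\sum_j(\int\phi\,\psi_j')^2\le C\|\phi\|^2_{\dot H^{1/2-H}}$ for step functions $\phi$. The last squared norm is a multiple of (\ref{wiener}), and the claim follows.

Let $\tilde B$ be a continuous centered Gaussian process with two independent components of covariance $\tilde R$. Let $(Z_j')$ be independent standard normal variables, and take $W$, $\tilde B$ and $(Z'_j)$ independent. Let $\mathcal G_t$ be the usual augmentation of the filtration generated by $W$, enlarged at time $0$ by $\tilde B$ and $(Z_j')$. Put
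\[
g_j=e^{i\vartheta_j}(Z_j'+iZ_j),\qquad B=\tilde B+c\sum_jg_j\psi_j .
\]
The pair $(Z_j,Z_j')$ is independent of $(\tilde B,\vartheta_j,(g_k)_{k>j})$. By rotation invariance, the $g_j$ are independent standard Gaussian vectors in $\R^2$, independent of $\tilde B$. Thus the series converges in $L^2$, and $B$ is an fBm, of which we take the continuous version. It is adapted, because $g_j$ is known when $I_j$ begins.

\textit{Step 2.} Let $\Delta_j$ denote the increment over $I_j$. The variables
\[
u_j\cdot g_j=Z_j'\cos Z_j+Z_j\sin Z_j
\]
are independent and identically distributed, with mean $e^{-1/2}$. So $u_j\cdot\Delta_jB=ce^{-1/2}h_j^H+\pi_j$, where
\[
\pi_j=u_j\cdot\Delta_j\tilde B+ch_j^H(u_j\cdot g_j-e^{-1/2}).
\]
The series $\sum_j\pi_j$ converges almost surely. For the second terms this holds because $\sum_jh_j^{2H}<\infty$. Given $W$, any finite sum of the first terms with indices $j\ge k$ is centered Gaussian, with variance at most $s_k^{2H}$. Their series therefore converges in every $L^p$, with tails of norm $O(k^{-(a-1)H})$, and the Borel--Cantelli lemma applies. Define
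\[
y_j=\exp\Big(-ce^{-1/2}\sum_{k<j}h_k^H+\sum_{k\ge j}\pi_k\Big).
\]
Then $y_j$ is $\mathcal G_{s_j}$-measurable and $y_j=y_{j+1}\exp(u_j\cdot\Delta_jB)$. Since $aH<1$, almost surely $y_j\to0$ faster than any power of $1/j$.

\textit{Step 3.} Define $Y^k$ on $[s_k,T]$, starting from $y_k$, as follows. It is constant on each $I_j'$. On $I_j$ it follows the flow of the Lipschitz vector field $\beta_j$ for the time $u_j\cdot(B_t-B_{\inf I_j})$. This process is adapted and positive, and it solves the equation by the chain rule.

For all large $j$ we have $y_{j+1}e^{2\|B\|_\infty}<\sqrt{h_j}$. For such $j$, on $I_j$,
\[
Y^{j+1}_t=y_{j+1}\exp\left(u_j\cdot(B_t-B_{\inf I_j})\right),
\]
and so $Y^{j+1}_{s_j}=y_j$. Hence, for $t>0$, $Y^k_t$ does not depend on $k$ once $k$ is large. Its limit $Y_t$ is adapted and positive, and we set $Y_0=0$. The $\gamma$-H\"{o}lder seminorms of $Y$ on the intervals $I_j$ are $O(y_{j+1})$, which is summable. Thus $Y\in C^\gamma([0,T])$. The equation holds on every $[s_k,T]$, and by continuity on $[0,T]$. This gives a second solution.
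\end{proof}

\end{document}
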